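# Complete stable minimal surfaces in ℝ⁴ are holomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete, connected, stable minimal surface immersed in $\mathbb R^4$ is a complex curve for some constant orthogonal complex structure. Micallef proved this in 1984 for oriented parabolic surfaces. We assume nothing about conformal type, orientability, topology, properness or area growth. The proof adapts the spinorial averaging of the second variation that Carlotto, Li and Wang introduced for closed surfaces in $S^4$. We combine it with a second averaging identity, weighted by the squared distance to a point, and a duality argument. We also prove a sharp lower bound for the Morse index of non-holomorphic minimal surfaces of finite total curvature in $\mathbb R^4$.

## 1. Introduction

Surfaces are connected and, except in Corollary 4, have no boundary. A minimal immersion $X:\Sigma\to\mathbb R^4$ is *stable* if the second variation of area is nonnegative for all compactly supported variations. We call $X$ *holomorphic* if some constant orthogonal complex structure on $\mathbb R^4$ preserves all its tangent planes. Holomorphic immersions are stable by Wirtinger's inequality. The stable Bernstein problem for surfaces in $\mathbb R^4$, which goes back to Micallef [M1], asks whether the converse holds for complete surfaces.

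### Previous results

In $\mathbb R^3$, complete orientable stable minimal surfaces are planes, by do Carmo–Peng [dCP], Fischer-Colbrie–Schoen [FCS] and Pogorelov [P]. Ros [R] removed the orientability assumption.

In $\mathbb R^4$, Micallef [M1, Theorem I] proved that a complete stable minimal surface is holomorphic if it is **oriented and parabolic**. This covers oriented surfaces of finite total curvature or quadratic area growth. Without parabolicity, results were known under restrictions on the Gauss map [M1, Sh].

There has been much recent work.

- Cheng–Karigiannis–Madnick [CKM] extended Micallef's theorem to parabolic surfaces in $\mathbb R^{2+2k}$ whose normal bundle has a parallel complex structure.
- Sagman–Thalmaier [ST] treated maps $\mathbb C\to\mathbb R^n$ and certain punctured planes.
- C. Li and Y. Wang [LW], extending Fraser–Schoen [FS], proved holomorphicity for complete oriented parabolic surfaces in $\mathbb R^n$ all of whose finite covers are stable.
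- Colding–Minicozzi [CM1] treated proper oriented stable surfaces in $\mathbb R^4$ of sublinear height, by showing that they are parabolic.

The surfaces in these four results are all oriented and parabolic.

### New results

**Theorem 1.** *Every complete stable minimal immersion $X:\Sigma\to\mathbb R^4$ of a surface is holomorphic. In particular, there is no complete nonorientable stable minimal surface in $\mathbb R^4$.*

The nonparabolic case and the nonorientable case are new. As far as I know, the latter is new even for finite total curvature. Theorem 1 contains the results in $\mathbb R^3$ quoted above, and its proof uses neither them nor Micallef's theorem.

The statement fails in high codimension [AMP]. It also fails if arbitrary branch points are allowed; see the introduction of [M2].

The method also bounds the Morse index. Let $K$ and $K^\perp$ denote the Gauss curvature and the normal curvature.

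**Theorem 2.** *Let $X:\Sigma\to\mathbb R^4$ be a complete non-holomorphic minimal immersion of finite total curvature, orientable or not, with ends of multiplicities $d_1,\dots,d_r$. Then*
$$
\operatorname{Ind}(X)\ \ge\ \frac12\sum_{j=1}^r(d_j+1)-1+\frac1{4\pi}\Big|\int_\Sigma K^\perp\Big| .
$$

Equality holds for the catenoid and for Enneper's surface in $\mathbb R^3\subset\mathbb R^4$, which have index one. Section 6 gives two applications of Theorem 1: the stable case in $\mathbb R^4$ of the narrow-cone question of Colding–Minicozzi [CM2], and a curvature estimate.

### The method

Carlotto, Li and Wang [CLW] associate a finite family of normal fields to each spinor field $\Psi$ on a closed minimal surface in $S^4$. The sum of their second variations is expressed through a Dirac operator applied to $\Psi$ [CLW, Proposition 3.6]. The equality case gives an extra first-order equation for $\Psi$ [CLW, Proposition 4.2]. This is our starting point.

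In $\mathbb R^4=\mathbb H$, a spinor field is a quaternion-valued function, and the Dirac operator $D$ is the one familiar from quaternionic surface theory [BFLPP]. Let $Q$ be the second variation and let $q$ run over $1,\mathbf i,\mathbf j,\mathbf k$. We prove
$$
\sum_q Q(\Psi q)=2\int|D\Psi|^2,\qquad\qquad \sum_q Q(\Psi qX)=2\int|X|^2|D\Psi|^2 .
$$
The first identity is the Euclidean counterpart of the one in [CLW]. The second is the main new ingredient. Its weight grows quadratically at infinity, and after a translation it vanishes at any chosen point of $\Sigma$.

On a complete stable non-holomorphic surface, the first identity shows that every harmonic spinor $\Phi$ with $\int|\Phi|^2/(1+|X|^2)<\infty$ is zero. The second identity produces a nonzero one, by a duality argument in the style of Hörmander's $L^2$ method. This duality replaces the Riemann–Roch argument of [CLW], and it needs no information on topology or conformal type.

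Stryker [St] recently gave a different spinorial proof of the two-sided theorem in $\mathbb R^3$, using index theory.

## 2. Preliminaries

### Quaternions

Identify $\mathbb R^4$ with $\mathbb H$, with inner product $\langle a,b\rangle=\operatorname{Re}(a\bar b)$. We use the rules
$$
\langle ab,c\rangle=\langle b,\bar ac\rangle=\langle a,c\bar b\rangle,\qquad a\bar b+b\bar a=2\langle a,b\rangle .
$$
In particular $a\bar b=-b\bar a$ when $a\perp b$. Sums over $q$ always run over $\{1,\mathbf i,\mathbf j,\mathbf k\}$. Since $\langle aqb,u\rangle=\langle q,\bar au\bar b\rangle$, we have
$$
\sum_q\langle aqb,u\rangle\,\bar q=b\,\bar u\,a. \tag{1}
$$
If $u$ runs over any orthonormal basis of $\mathbb H$, then
$$
\sum_u u\bar xu=\sum_u\big(2\langle u,x\rangle-x\bar u\big)u=-2x. \tag{2}
$$

### Second variation

Let $X:\Sigma\to\mathbb H$ be a minimal immersion. Integrals are taken with respect to the induced area measure, which requires no orientation.

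Let $e_1,e_2$ be a local orthonormal tangent frame, and write $\partial_i$ for differentiation along $e_i$. We identify $e_i$ with the quaternion $\partial_iX$. Let $A_{ij}=(\partial_ie_j)^\perp$ be the second fundamental form. Minimality gives
$$
\Delta X=A_{11}+A_{22}=0,\qquad \operatorname{div}X^\top=2 .
$$

It is convenient to allow variation fields $V\in C_c^\infty(\Sigma,\mathbb H)$ that are not normal. Expanding the area element of $X+tV$ gives the standard formula
$$
Q(V):=\frac{d^2}{dt^2}\Big|_{0}\operatorname{Area}(X+tV)=\int_\Sigma F(V),
$$
where
$$
F(V)=\sum_i|(\partial_iV)^\perp|^2+\Big(\sum_i\langle\partial_iV,e_i\rangle\Big)^2-\sum_{i,j}\langle\partial_iV,e_j\rangle\langle\partial_jV,e_i\rangle . \tag{3}
$$
The derivative at $t=0$ of the mean curvature vector $g_t^{ij}\big(\nabla_i\nabla_j(X+tV)\big)^{\perp_t}$ is
$$
LV=(\Delta V)^\perp-2\sum_{i,j}\langle\partial_iV,e_j\rangle A_{ij}. \tag{4}
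$$
Differentiating the first variation formula shows that the symmetric bilinear form of $Q$ is
$$
Q(V,W)=-\int_\Sigma\langle LV,W\rangle . \tag{5}
$$
Since $LV$ is normal, (5) and symmetry give $Q(V)=Q(V^\perp)$. So stability means that $Q\ge0$ on $C_c^\infty(\Sigma,\mathbb H)$, and $\operatorname{Ind}(X)$ is the index of $Q$ on this space.

### Dirac operators

For $\Psi:\Sigma\to\mathbb H$ set
$$
D\Psi=\sum_i\bar e_i\,\partial_i\Psi,\qquad D'\Psi=\sum_i e_i\,\partial_i\Psi .
$$
These operators do not depend on the frame, so they are globally defined even if $\Sigma$ is nonorientable. They are elliptic, because their symbols are left multiplications by nonzero quaternions.

Since $\Delta X=0$, the tangent field $\sum_i\langle e_i\Phi,\Psi\rangle e_i$ has divergence $\langle D'\Phi,\Psi\rangle+\langle\Phi,D\Psi\rangle$. Hence the formal adjoint of $D$ is $-D'$.

The mirror image $\bar X$ is a minimal immersion with the same induced metric and the same index as $X$. It is holomorphic if and only if $X$ is. **The operator $D$ of $\bar X$ is the operator $D'$ of $X$.**

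### The Gauss map

Put $m=\bar e_2e_1$. This is a unit imaginary quaternion. It is unchanged when the frame is rotated, and it changes sign when the frame is reflected. We have
$$
e_2m=e_1,\qquad e_1m=-e_2,\qquad m\bar e_1=\bar e_2,\qquad m\bar e_2=-\bar e_1. \tag{6}
$$
Thus right multiplication by $m$ is an orthogonal complex structure that preserves the tangent plane, and hence the normal plane.

Choose a local unit normal $\nu_1$ and put $\nu_2=\nu_1m$. Write $h^\alpha_{ij}=\langle A_{ij},\nu_\alpha\rangle$ and define
$$
c=(h^1_{11}+h^2_{12})+(h^1_{12}-h^2_{11})\,m .
$$
When we differentiate $e_2m=e_1$, the tangential connection terms cancel, leaving $e_2\,\partial_im=A_{i1}-A_{i2}m$. Therefore
$$
e_2\,\partial_1m=\nu_1\bar c,\qquad \partial_2m=(\partial_1m)\,m,\qquad |dm|^2=2|c|^2. \tag{7}
$$
The function $|dm|^2$ is globally defined. Let $U(X)\subset\Sigma$ be the open set on which it is positive.

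**Lemma 2.1.** *If $X$ is not holomorphic, then $U(X)$ and $U(\bar X)$ are dense in $\Sigma$.*

*Proof.* In isothermal coordinates $X$ is harmonic, so $|dm|^2$ is real analytic. If it vanishes on a nonempty open set, it vanishes on all of $\Sigma$. The pair $\{\pm m\}$ is then a constant pair $\{\pm m_0\}$. Right multiplication by $m_0$ preserves every tangent plane, so $X$ is holomorphic. The same argument applies to $\bar X$. ∎

## 3. The averaging identities

The identities in this section are pointwise, and they hold for every minimal immersion. Throughout, $\Psi:\Sigma\to\mathbb H$ is smooth, and $Y$ denotes either the constant $1$ or the position vector $X$. We use the four variation fields $\Psi qY$. By (1), for every $u\in\mathbb H$,
$$
M_i(u):=\sum_q\langle\partial_i(\Psi qY),u\rangle\,\bar q=Y\bar u\,\partial_i\Psi+(\partial_iY)\,\bar u\,\Psi. \tag{8}
$$

**Proposition 3.1.** *We have*
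$$
\sum_qF(\Psi q)=2|D\Psi|^2, \tag{9}
$$
$$
\sum_qF(\Psi qX)=2|X|^2|D\Psi|^2+4\operatorname{div}\big(|\Psi|^2X^\top\big). \tag{10}
$$
*Consequently, if $\Psi$ has compact support and $Y\in\{1,X\}$, then*
$$
\sum_qQ(\Psi qY)=2\int_\Sigma|Y|^2|D\Psi|^2. \tag{11}
$$

*Proof.* The four quaternions $\bar q$ are orthonormal, so (3) gives
$$
\sum_qF(\Psi qY)=\sum_{i,\alpha}|M_i(\nu_\alpha)|^2+\Big|\sum_iM_i(e_i)\Big|^2-\sum_{i,j}\langle M_i(e_j),M_j(e_i)\rangle .
$$
We insert (8) and sort the terms into three groups.

*Terms quadratic in $d\Psi$.* Their sum is
$$
2|Y|^2\Big(|\partial_1\Psi|^2+|\partial_2\Psi|^2+\langle\bar e_1\partial_1\Psi,\bar e_2\partial_2\Psi\rangle-\langle\bar e_2\partial_1\Psi,\bar e_1\partial_2\Psi\rangle\Big).
$$
Since $e_2\bar e_1=-e_1\bar e_2$, the second inner product is the negative of the first. The sum is therefore $2|Y|^2|D\Psi|^2$. For $Y=1$ there are no other terms, which proves (9). From now on let $Y=X$, so that $\partial_iY=e_i$.

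*Terms quadratic in $\Psi$.* Their sum is
$$
\sum_{i,\alpha}|e_i\bar\nu_\alpha\Psi|^2+|2\Psi|^2-\sum_{i,j}\langle e_i\bar e_j\Psi,e_j\bar e_i\Psi\rangle=(4+4-0)|\Psi|^2=8|\Psi|^2 .
$$

*Mixed terms.* Their sum is
$$
2\sum_i\Big(\sum_\alpha\langle X\bar\nu_\alpha\partial_i\Psi,e_i\bar\nu_\alpha\Psi\rangle+\langle X\bar e_i\partial_i\Psi,2\Psi\rangle-\sum_j\langle X\bar e_j\partial_i\Psi,e_j\bar e_i\Psi\rangle\Big).
$$
This equals $2\sum_i\langle\partial_i\Psi,C_i\Psi\rangle$, where
$$
C_i=\sum_\alpha\nu_\alpha\bar Xe_i\bar\nu_\alpha+2e_i\bar X-\sum_je_j\bar Xe_j\bar e_i .
$$
Use $e_i\bar\nu_\alpha=-\nu_\alpha\bar e_i$, and then apply (2) to the basis $e_1,e_2,\nu_1,\nu_2$. This gives
$$
C_i=-\Big(\sum_uu\bar Xu\Big)\bar e_i+2e_i\bar X=2X\bar e_i+2e_i\bar X=4\langle X,e_i\rangle .
$$
So the mixed terms add up to $4\langle X^\top,\nabla|\Psi|^2\rangle$.

Since $\operatorname{div}X^\top=2$, the last two groups add up to $4\operatorname{div}(|\Psi|^2X^\top)$. This proves (10), and (11) follows by integration. ∎

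Next set
$$
f=D\Psi=\bar e_1\partial_1\Psi+\bar e_2\partial_2\Psi,\qquad Z=\bar e_1\partial_1\Psi-\bar e_2\partial_2\Psi .
$$
Together these determine $d\Psi$:
$$
\partial_1\Psi=\tfrac12e_1(f+Z),\qquad \partial_2\Psi=\tfrac12e_2(f-Z). \tag{12}
$$
The next identity recovers $Z$ from $f$ and the fields $L(\Psi qY)$ wherever $Yc\ne0$.

**Proposition 3.2.** *Let $\lambda=0$ if $Y=1$, and $\lambda=1$ if $Y=X$. Then*
$$
\sum_q\langle L(\Psi qY),\nu_1\rangle\,\bar q=Y\bar\nu_1D'f-2\lambda\,\nu_1f-Yc\,Z. \tag{13}
$$

*Proof.* Put $T_\alpha=\sum_{i,j}h^\alpha_{ij}\,\bar e_j\,\partial_i\Psi$. By (6), $mZ=\bar e_2\partial_1\Psi+\bar e_1\partial_2\Psi$. Since $h^\alpha$ is symmetric and trace-free, we get $T_\alpha=(h^\alpha_{11}+h^\alpha_{12}m)Z$. Hence
$$
T_1-mT_2=cZ. \tag{14}
$$

We compute the two terms of (4) separately. Since $\Delta Y=0$ and $\partial_iY=\lambda e_i$, formula (1) gives
$$
\sum_q\langle\Delta(\Psi qY),\nu_1\rangle\,\bar q=Y\bar\nu_1\Delta\Psi+2\lambda\sum_ie_i\bar\nu_1\partial_i\Psi=Y\bar\nu_1\Delta\Psi-2\lambda\nu_1f .
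$$
Since $\sum_{i,j}h^1_{ij}e_i\bar e_j=h^1_{11}+h^1_{22}=0$, formula (8) gives $\sum_{i,j}h^1_{ij}M_i(e_j)=YT_1$. The left side of (13) is therefore
$$
Y(\bar\nu_1\Delta\Psi-2T_1)-2\lambda\nu_1f. \tag{15}
$$

Finally, computing in a tangent frame that is parallel at the given point, we obtain the frame-independent formula
$$
D'D\Psi=\sum_{i,j}e_j\bar e_i\,\nabla^2\Psi(e_i,e_j)+\sum_{i,j}e_j\bar A_{ij}\,\partial_i\Psi=\Delta\Psi-\sum_{i,j}A_{ij}\bar e_j\,\partial_i\Psi .
$$
Thus $\Delta\Psi=D'f+\nu_1T_1+\nu_2T_2$. Using $\bar\nu_1\nu_2=m$ and (14), we get
$$
\bar\nu_1\Delta\Psi-2T_1=\bar\nu_1D'f-cZ .
$$
Substituting into (15) proves (13). ∎

## 4. Proof of Theorem 1

Stability is used only through the following lemma.

**Lemma 4.1.** *Let $X$ be a stable minimal immersion and let $Y\in\{1,X\}$. Suppose that $\Psi_k\in C_c^\infty(\Sigma,\mathbb H)$ satisfy*
$$
\int_\Sigma|Y|^2|D\Psi_k|^2\to0 .
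$$
*Then $d\Psi_k\to0$ in the sense of distributions on the open set $U(X)\cap\{Y\ne0\}$.*

*Proof.* By stability, each of the four terms on the left of (11) is nonnegative. So $Q(\Psi_kqY)\to0$ for each $q$. For $W\in C_c^\infty(\Sigma,\mathbb H)$, formula (5) and the Cauchy–Schwarz inequality for the nonnegative form $Q$ give
$$
\Big|\int\langle L(\Psi_kqY),W\rangle\Big|\le Q(\Psi_kqY)^{1/2}\,Q(W)^{1/2}\to0 .
$$
Thus $L(\Psi_kqY)\to0$ in distributions.

Now work on an open subset of $U(X)\cap\{Y\neq0\}$ that carries frames as in Section 2. Let $f_k,Z_k$ be the quantities associated with $\Psi_k$. On this set $f_k\to0$ in $L^2_{\rm loc}$, so $f_k$ and $D'f_k$ tend to zero in distributions. By (13), $YcZ_k\to0$ in distributions. The smooth function $Yc$ has no zeros on this set, by (7). Hence $Z_k\to0$ in distributions, and (12) finishes the proof. ∎

The case $Y=1$ gives a vanishing theorem.

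**Proposition 4.2.** *Let $X$ be a complete, stable, non-holomorphic minimal immersion. If $\Phi:\Sigma\to\mathbb H$ is smooth and*
$$
D'\Phi=0,\qquad\int_\Sigma\frac{|\Phi|^2}{1+|X|^2}<\infty, \tag{16}
$$
*then $\Phi=0$.*

*Proof.* Condition (16) is unaffected by translating $X$, so assume $X(p)=0$ for some $p\in\Sigma$. Let $B_k$ be the intrinsic ball of radius $k$ about $p$. By completeness, for each integer $k\geq1$ there is $\eta_k\in C_c^\infty(B_{3k})$ with $0\le\eta_k\le1$, $\eta_k=1$ on $B_k$, and $|\nabla\eta_k|\le1/k$. Since $|X|\le3k$ on $B_{3k}$,
$$
|\nabla\eta_k|^2\le\frac{10}{1+|X|^2}\,\mathbf 1_{\Sigma\setminus B_k}. \tag{17}
$$
By (16) and (17),
$$
\int|D'(\eta_k\Phi)|^2=\int|\nabla\eta_k|^2|\Phi|^2\to0 .
$$
Apply Lemma 4.1 to the stable immersion $\bar X$, with $Y=1$. It shows that $d(\eta_k\Phi)\to0$ in distributions on $U(\bar X)$. On any compact set, $\eta_k\Phi=\Phi$ for large $k$. Hence $d\Phi=0$ on $U(\bar X)$, which is dense by Lemma 2.1. So $\Phi$ is constant.

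It remains to show that $\int(1+|X|^2)^{-1}=\infty$. The function $w=\log(1+|X|^2)$ satisfies
$$
|\nabla w|\le\frac2{(1+|X|^2)^{1/2}},\qquad \Delta w=\frac4{1+|X|^2}-\frac{4|X^\top|^2}{(1+|X|^2)^2}>0 .
$$
By (17), for every $k\geq 1$,
$$
0<\int_{B_1}\Delta w\le\int\eta_k\Delta w=-\int\langle\nabla\eta_k,\nabla w\rangle\le2\sqrt{10}\int_{\Sigma\setminus B_k}\frac1{1+|X|^2}.
$$
If $(1+|X|^2)^{-1}$ were integrable, the right side would tend to zero. So it is not integrable, and (16) forces the constant $\Phi$ to vanish. ∎

The case $Y=X$ gives an existence theorem.

**Proposition 4.3.** *Let $X$ be a stable, non-holomorphic minimal immersion. Then (16) has a smooth solution $\Phi\not\equiv0$.*

*Proof.* By Lemma 2.1 we can choose $p\in U(X)$. Translate so that $X(p)=0$. Choose a disc $\Omega\subset U(X)$ around $p$, with isothermal coordinates $(x,y)$, so small that $X\ne0$ on $\Omega\setminus\{p\}$. Fix a real function $\beta\in C_c^\infty(\Omega)$ that equals $1$ near $p$. Define the real linear functional
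$$
\Lambda(\Psi)=\int_\Sigma\langle\beta,D\Psi\rangle,\qquad\Psi\in C_c^\infty(\Sigma,\mathbb H).
$$

*Step 1: $\Lambda(\Psi)$ depends only on $d\Psi$ away from $p$.* We have $\langle1,D\Psi\rangle=\sum_i\langle\partial_iX,\partial_i\Psi\rangle$. By conformal invariance,
$$
\Lambda(\Psi)=\int_\Omega\beta\big(\langle X_x,\Psi_x\rangle+\langle X_y,\Psi_y\rangle\big)\,dx\,dy .
$$
Since $X$ is harmonic on the disc $\Omega$, there is $X^*:\Omega\to\mathbb H$ with $X^*_y=X_x$ and $X^*_x=-X_y$. Substitute these and integrate by parts. The terms containing $\Psi_{xy}$ cancel, leaving
$$
\Lambda(\Psi)=\int_\Omega\big(\langle\beta_xX^*,\Psi_y\rangle-\langle\beta_yX^*,\Psi_x\rangle\big)\,dx\,dy. \tag{18}
$$
The functions $\beta_xX^*$ and $\beta_yX^*$ are smooth, with compact support in $\Omega\setminus\{p\}\subset U(X)\cap\{X\ne0\}$.

*Step 2: an a priori estimate.* We claim that there is $C<\infty$ such that
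$$
|\Lambda(\Psi)|\le C\,\big\||X|\,D\Psi\big\|_{L^2(\Sigma)}\qquad\text{for all }\Psi\in C_c^\infty(\Sigma,\mathbb H). \tag{19}
$$
Otherwise there are $\Psi_k$ with $\Lambda(\Psi_k)=1$ and $\||X|D\Psi_k\|_{L^2}\to0$. Lemma 4.1 with $Y=X$, together with (18), then gives $\Lambda(\Psi_k)\to0$. This is a contradiction.

*Step 3: duality.* By (19), the rule $|X|D\Psi\mapsto\Lambda(\Psi)$ is a well-defined bounded linear functional on a subspace of the real Hilbert space $L^2(\Sigma,\mathbb H)$. By the Hahn–Banach and Riesz theorems, there is $G\in L^2(\Sigma,\mathbb H)$ with
$$
\int\langle\beta,D\Psi\rangle=\int\langle|X|G,D\Psi\rangle\qquad\text{for all }\Psi\in C_c^\infty(\Sigma,\mathbb H).
$$
So $\Phi=\beta-|X|G\in L^2_{\rm loc}$ is a weak solution of $D'\Phi=0$ on all of $\Sigma$. It is smooth by elliptic regularity, and
$$
\int\frac{|\Phi|^2}{1+|X|^2}\le2\int\beta^2+2\int|G|^2<\infty .
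$$

If $\Phi\equiv0$, then $|G|=1/|X|\ge1/\operatorname{dist}(p,\cdot)$ almost everywhere near $p$. This contradicts $G\in L^2$, because $\Sigma$ is two-dimensional. Hence $\Phi\not\equiv0$. ∎

*Proof of Theorem 1.* If $X$ were complete, stable and not holomorphic, Propositions 4.2 and 4.3 would contradict each other. So $X$ is holomorphic. The complex structure then orients the tangent planes continuously, so $\Sigma$ is orientable. ∎

## 5. Proof of Theorem 2

In the frames of Section 2,
$$
K=-|A_{11}|^2-|A_{12}|^2,\qquad K^\perp=2(h^1_{11}h^2_{12}-h^1_{12}h^2_{11}),\qquad |c|^2=|K|+K^\perp .
$$
The space of orthonormal triples $(e_1,e_2,\nu_1)$ in $\mathbb R^4$ is connected. So all frames $(e_1,e_2,\nu_1,\nu_1m)$ induce the same orientation of $\mathbb R^4$. It follows that $K^\perp$ is globally defined, and that it changes sign when $X$ is replaced by $\bar X$. We may therefore assume $\int K^\perp\le0$.

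We use the following facts from Chern–Osserman [CO]. A complete minimal surface of finite total curvature is conformally a closed surface $\widehat\Sigma$ with $r$ points removed. In a conformal coordinate $z$ at the $j$-th puncture, the $\mathbb C^4$-valued function $\partial X/\partial z$ has a pole of order $d_j+1$. The tangent planes extend smoothly to $\widehat\Sigma$, and
$$
\frac1{2\pi}\int_\Sigma|K|=\sum_j(d_j+1)-\chi(\widehat\Sigma). \tag{20}
$$
For nonorientable $\Sigma$, these facts follow by passing to the orientation cover. Its deck involution extends to the compactification. The extension has no fixed points, because an antiholomorphic involution has no isolated fixed points.

Let $\mathcal H$ be the real vector space of smooth maps $\Psi:\widehat\Sigma\to\mathbb H$ with $D\Psi=0$ on $\Sigma$. Theorem 2 follows at once from the next two lemmas.

**Lemma 5.1.** $\dim_{\mathbb R}\mathcal H\le4\operatorname{Ind}(X)+4$.

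*Proof.* We may assume that $k=\operatorname{Ind}(X)$ is finite. By (3), $|F(V)|\le C|dV|^2$. The Dirichlet integral is conformally invariant, so $Q=\int F$ is defined on $\mathcal V=C^\infty(\widehat\Sigma,\mathbb H)$ and is continuous for the Dirichlet seminorm. Logarithmic cutoffs at the punctures show that $C_c^\infty(\Sigma,\mathbb H)$ is dense in $\mathcal V$ for this seminorm. Hence $Q$ has index $k$ on $\mathcal V$.

Choose a $k$-dimensional subspace $E\subset\mathcal V$ on which $Q$ is negative definite, and let $E'$ be its $Q$-orthogonal complement. Then $\mathcal V=E\oplus E'$, and $Q\ge0$ on $E'$.

Requiring $\Psi q\in E'$ for all four $q$ imposes at most $4k$ real linear conditions on $\Psi\in\mathcal H$. Suppose $\Psi$ satisfies them. By (9), $\sum_qQ(\Psi q)=0$, so each $Q(\Psi q)=0$. By Cauchy–Schwarz, $\Psi q$ is $Q$-orthogonal to $E'$. It is also $Q$-orthogonal to $E$, so $L(\Psi q)=0$.

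Now (13) with $Y=1$ and $f=0$ gives $Z=0$ on the dense set $U(X)$. By (12), $\Psi$ is constant. Thus $\dim_{\mathbb R}\mathcal H\le 4k+4$. ∎

**Lemma 5.2.** $\displaystyle\frac14\dim_{\mathbb R}\mathcal H\ge\frac12\sum_j(d_j+1)-\frac1{4\pi}\int_\Sigma K^\perp$.

*Proof.* Put $N=\frac1{4\pi}\int_\Sigma(|K|-K^\perp)$. By (20), we must show that $\dim_{\mathbb R}\mathcal H\ge4N+2\chi(\widehat\Sigma)$.

*The oriented case.* Use oriented frames, and let $n=e_2\bar e_1$. This is the Gauss map $m$ of $\bar X$, so (7) gives
$$
\partial_2n=(\partial_1n)n,\qquad|\partial_1n|^2=|K|-K^\perp .
$$
Thus $n:\widehat\Sigma\to S^2$ is a conformal branched covering with $N$ sheets. It is nonconstant by Lemma 2.1.

Regard $\mathbb H$ as a complex vector space by right multiplication by $\mathbf i$. The map $Pv=\frac12(v+nv\mathbf i)$ is the orthogonal projection onto the complex line bundle
$$
\ell=\{v:nv=-v\mathbf i\}\subset\widehat\Sigma\times\mathbb H ,
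$$
and $\widehat\Sigma\times\mathbb H=\ell\oplus\ell\,\mathbf j$.

We have $e_1D=\partial_1-n\partial_2$. Since $n$ anticommutes with $\partial_1n$, we have $\partial_1n-n\partial_2n=0$. Hence $e_1D$ commutes with $P$. For a section $\sigma$ of $\ell$, it follows that
$$
e_1D\sigma=P\partial_1\sigma+(P\partial_2\sigma)\,\mathbf i .
$$
This is the Cauchy–Riemann operator of the connection $P\circ d$, which makes $\ell$ a holomorphic line bundle on $\widehat\Sigma$. Therefore $\mathcal H=H^0(\ell)\oplus H^0(\ell)\,\mathbf j$.

To find the degree of $\ell$, choose a constant $v\ne0$ such that $n_0=v\mathbf iv^{-1}$ is a regular value of $n$. Then $Pv=\frac12(n-n_0)v\mathbf i$ is a holomorphic section with exactly $N$ zeros, all simple. So $\deg\ell=N$, and Riemann–Roch gives
$$
\dim_{\mathbb R}\mathcal H=4\dim_{\mathbb C}H^0(\ell)\ge4N+2\chi(\widehat\Sigma).
$$

*The nonorientable case.* Construct $\ell$ on the orientation cover of $\widehat\Sigma$. There it has degree $2N$, so $\dim_{\mathbb C}H^0(\ell)\ge2N+\chi(\widehat\Sigma)$. The deck involution $\tau$ commutes with $D$. It satisfies $n\circ\tau=-n$, so it exchanges $\ell$ and $\ell\,\mathbf j$. Hence $\sigma\mapsto\sigma+\sigma\circ\tau$ is an injective real linear map from $H^0(\ell)$ to $\mathcal H$. Again $\dim_{\mathbb R}\mathcal H\ge4N+2\chi(\widehat\Sigma)$. ∎

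## 6. Two applications

Let $\Pi\subset\mathbb R^4$ be a two-plane, and write $x=x'+x''$ with $x'\in\Pi$ and $x''\perp\Pi$. Put
$$
S_{\varepsilon,b}=\{x:|x''|\le\varepsilon|x'|+b\}.
$$
The narrow-cone question of Colding–Minicozzi [CM2] asks whether a properly immersed minimal surface in $S_{\varepsilon,b}$ must have quadratic area growth when $\varepsilon$ is small. They note that an oriented stable counterexample in $\mathbb R^4$ would have to be nonparabolic. Theorem 1 shows that there is no stable counterexample.

**Corollary 3.** *A properly immersed stable minimal surface in $\mathbb R^4$ that lies in $S_{\varepsilon,b}$ for some $\varepsilon<1$ has quadratic area growth. Its image is an affine algebraic curve for some orthogonal complex structure.*

*Proof.* A proper immersion is complete, so the surface is holomorphic by Theorem 1. Let $\theta\in[0,\pi/2]$ be the Kähler angle of $\Pi$. By [CM2, Theorem 0.1(i),(ii)], a proper holomorphic curve in $S_{\varepsilon,b}$ with $\varepsilon<\cot(\theta/2)$ has algebraic image and quadratic area growth. This applies because $\cot(\theta/2)\ge1$. ∎

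By [CM2, Theorem 0.1(iii)], the conclusion fails for every $\varepsilon>1$.

Since Theorem 1 needs no area bound, it applies directly to blow-up limits. Every minimal surface in $\mathbb R^4$ satisfies $|K^\perp|\le|K|$. Holomorphic curves give equality, since for them $A_{12}=\pm JA_{11}$, where $J$ is the complex structure. The following extends Schoen's curvature estimate [Sc] from $\mathbb R^3$, where $K^\perp=0$.

**Corollary 4.** *For each $\delta\in(0,1]$ there is a constant $C(\delta)$ with the following property. If $X:\Sigma\to\mathbb R^4$ is a stable minimal immersion of a compact surface with boundary and $|K^\perp|\le(1-\delta)|K|$, then*
$$
|A|(x)\,\operatorname{dist}_\Sigma(x,\partial\Sigma)\le C(\delta)\qquad\text{for all }x\in\Sigma .
$$

*Proof.* Suppose that along a sequence of such immersions, the maximum of the left side tends to infinity. Translate a maximum point to the origin, and rescale so that $|A|=1$ there. The rescaled surfaces have $|A|\le2$ on intrinsic balls about these points whose radii tend to infinity.

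By the standard compactness theorem for minimal immersions with bounded curvature, a subsequence converges smoothly, in the pointed sense, to a complete minimal immersion with $|A|=1$ at the base point. Compact subdomains of the limit embed in the approximating surfaces, so the limit is stable. It also satisfies $|K^\perp|\le(1-\delta)|K|$.

By Theorem 1 the limit is holomorphic, so $|K^\perp|=|K|$. Hence $K\equiv0$, which contradicts $|A|=1$ at the base point. ∎

The curves $\{zw=t\}\subset\mathbb C^2$, with $t\to0$, show that there is no such estimate for $\delta=0$.
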